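\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Interaction of three fan waves]{On the expansion of a trihedral corner of gas into vacuum: interaction of three fan waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Expansion in vacuum; three-dimensional Riemann problem; triple wave; Goursat problem; uniqueness.}

\begin{abstract}
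We study a polytropic gas at rest which fills a trihedral corner and is surrounded by vacuum. This is the three-dimensional counterpart of the expansion of a wedge of gas, and it is a Riemann problem whose solution depends on all three space variables. For $1<\gamma<2$ an explicit solution is known when the three dihedral angles equal $\arccos\frac{\gamma-1}{2}$. We prove that all corners near this one have a global shock-free self-similar solution of the Euler equations, and that it is the only bounded admissible weak solution. The admissible range of angles is controlled as $\gamma\to1$, and it contains the octant when $\gamma$ is close to $1$. The interaction of the three fan waves leads to a quasilinear Goursat problem in $2+1$ dimensions, which is singular at the vacuum and whose data have limited smoothness. We solve it by combining a fractional energy estimate with the damping that the expansion produces.
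\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Expansion into vacuum of a corner of gas}
We consider the three-dimensional (3D) isentropic Euler system
\begin{equation}\label{Euler}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\qquad p=\rho^\gamma/\gamma .
\end{equation}
Let $n_1,n_2,n_3$ be linearly independent unit vectors, and let $K=\{x:\ n_i\cdot x>0,\ i=1,2,3\}$. The dihedral angles of $K$ are given by $\cos\theta_{ij}=-n_i\cdot n_j$. We prescribe the data
\begin{equation}\label{initial}
(\rho,u)(x,0)=(1,0)\quad\text{in }K,\qquad\text{vacuum outside }K.
\end{equation}

For a two-dimensional (2D) wedge this problem is classical. Suchkov \cite{Suc} found an explicit solution for one particular angle. Li \cite{Li1} and Li and Zheng \cite{LZ} solved the problem for general angles; see also \cite{LYZ}. Lai \cite{Lai1,Lai2,Lai3} treated van der Waals gases, including the interaction of composite waves with sonic shocks, and Lai and Sheng \cite{LS} recently studied further 2D interactions for nonconvex gases. In all these works the self-similar equations have two independent variables, and the estimates come from integration along characteristic curves.

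In three dimensions that method is no longer available. The analogue of Suchkov's solution, which requires one special corner for each $\gamma$, goes back to Sidorov \cite{Sid1,Sid2}. Apart from explicit solutions and solutions with a continuous symmetry, we know of no global self-similar solution of a Riemann problem for \eqref{Euler} that depends on all three variables. The constructions of multidimensional rarefaction waves by Alinhac \cite{Al}, Luo and Yu \cite{LY}, and Jia and Luo \cite{JL} are local in time and start from a smooth interface. There is also a new phenomenon: three interacting waves can create a singularity which none of them carries. This was shown for semilinear equations by Rauch and Reed \cite{RR}. A local triple interaction for a quasilinear system was studied by Luk and Van de Moortel \cite{LV}.

\subsection{Systems for potential flow}
Put
$$k=\frac{\gamma-1}2,\qquad \ka=\frac1k,\qquad c=\rho^k,\qquad \xi=\frac xt .$$
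A self-similar irrotational flow has velocity $u=\nabla\phi(\xi)$ and pseudo-velocity $U=u-\xi$. It solves \eqref{Euler} if
\begin{equation}\label{pot}
G:D^2\phi=0,\qquad G=c^2I-U\otimes U,\qquad |U|^2+\ka c^2=|\xi|^2-2\phi .
\end{equation}
We shall use the unknown $r>0$ defined by $r^2=\ka(|\xi|^2-2\phi)$, and we write $\la=kr$. Then
\begin{equation}\label{rec}
U=-\la\nabla r,\qquad c=\la\sqrt{1-k|\nabla r|^2},\qquad D^2\phi=I-k\nabla r\otimes\nabla r-\la D^2r .
\end{equation}
In $n$ space dimensions, \eqref{pot} becomes
\begin{equation}\label{req}
\la\Big(\Delta r-\frac{D^2r(\nabla r,\nabla r)}{1-k|\nabla r|^2}\Big)=n-(1+k)|\nabla r|^2 .
\end{equation}

\subsection{Interaction of three fan waves}
Let $\zeta_i=n_i\cdot\xi$. Away from the edges of $K$, the gas expands as three planar fan waves
$$\phi_i=-\frac\ka2+\frac{(\zeta_i-1)^2}{2(1+k)},\qquad c=\frac{1+k\zeta_i}{1+k},\qquad -\ka\le\zeta_i\le1 .$$
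Along the edges they interact in pairs and form three double waves, which are the solutions of the wedge problem. All three fans meet at the point $P$ where $\zeta_1=\zeta_2=\zeta_3=1$. Behind $P$ lies the triple wave, which is to be determined.

Set
\begin{equation}\label{delta}
\delta=\max_{i\ne j}\Big|\cos\theta_{ij}-\frac{\gamma-1}2\Big| .
\end{equation}
The value $\delta=0$ is possible exactly when $\gamma<2$. In that case the fans superpose linearly, and we obtain Sidorov's solution
\begin{equation}\label{explicit}
u=\sum_i\frac{\min(\zeta_i-1,0)}{1+k}\,n_i,\qquad c=1+k\sum_i\frac{\min(\zeta_i-1,0)}{1+k}\qquad\text{where }c>0 .
\end{equation}
Write $\xi=(y,z)$, with $y\in\R^2$ and the $z$-axis along $n_1+n_2+n_3$. In the triple wave of \eqref{explicit} we have
$$r=p_*(z-z_0),\qquad p_*^2=\frac3{1+k},\qquad \nabla u=A_*:=\operatorname{diag}\Big(1,1,\frac{1-2k}{1+k}\Big).$$

\subsection{Main theorem}
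A \emph{bounded admissible weak solution} is a pair $\rho\ge0$, $u$ in $L^\infty$ that satisfies \eqref{Euler} and the local energy inequality in the sense of distributions, with the initial data included.

\begin{thm}[Main theorem]\label{main}
For every $\gamma_1\in(1,2)$ there is $\delta_0>0$ with the following property. Suppose that
\begin{equation}\label{small}
1<\gamma\le\gamma_1\qquad\text{and}\qquad \delta\le\delta_0(\gamma-1)^{4/5}.
\end{equation}
Then the problem \eqref{Euler}, \eqref{initial} has a global self-similar solution such that:
\begin{enumerate}
\item With a suitable extension of $u$ to the vacuum, $c$ and $u$ are Lipschitz functions of $\xi\in\R^3$, and $\nabla u$ is symmetric and nonnegative. In particular there are no shocks.
\item The gas consists of the state at rest, three fans, three double waves, and a triple wave in a bounded region $\mathcal T$. In $\mathcal T$ the flow is $C^1$ and pseudo-supersonic, and $\nabla u$ is positive definite. The boundary of $\mathcal T$ consists of three characteristic surfaces and a vacuum boundary. The latter is a Lipschitz graph which is $C^1$ in its interior.
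\item Every bounded admissible weak solution of \eqref{Euler}, \eqref{initial}, self-similar or not, has the same density and momentum.
\end{enumerate}
\end{thm}

For $\gamma=5/3$ the theorem covers all corners near that of the regular tetrahedron. No symmetry is assumed. The octant has $\delta=(\gamma-1)/2$, and the exponent in \eqref{small} is less than $1$. So we also obtain the following.

\begin{cor}
There is $\gamma_0>1$ such that the conclusions of Theorem \ref{main} hold for the octant $K=\{x_1,x_2,x_3>0\}$ whenever $1<\gamma\le\gamma_0$.
\end{cor}

\subsection{Overview}
We take $s=-r$ as a time variable. The vacuum boundary then becomes the fixed surface $s=0$, and \eqref{req} becomes a quasilinear wave equation with friction coefficient $(\ka-2)/r$. There are three difficulties.

First, the characteristic boundaries are piecewise smooth but not smooth (Remark \ref{rough}). We therefore work with a velocity in $H^{2+\sigma}$ for a small $\sigma>0$, which is just enough to control its gradient.

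Second, the data need not decay as $r\to0$. We measure the solution on discs of radius $\la$, with a weight that records how far a point lies behind the characteristic boundary.

Third, the interaction region has length about $\ka$, while the waves vary on the scale $1$ near $P$. For the octant, $\delta\ka=1$. To reach this case we must gain a power of $\ka$, and we obtain it from the diffusive behavior of low frequencies.

In Section 2 we construct the characteristic boundaries and the data on them. In Section 3 we solve a linear Goursat problem. In Section 4 we prove estimates that are uniform up to the vacuum. In Section 5 we assemble the solution and prove its uniqueness.

Throughout, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\gamma_1$. This is possible because all coefficient functions below are smooth in $k\in[0,(\gamma_1-1)/2]$. After a rotation, the $n_i$ are within $O(\delta)$ of a configuration with $\delta=0$. We write $f\simeq f_*$ if $f_*$ is the constant value that $f$ takes in the solution \eqref{explicit} and
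$$\la^j|\nabla^j(f-f_*)|\lesssim\delta\qquad(0\le j\le j_0).$$
On curves and surfaces the derivatives are tangential. We start with $j_0=12$ and lose a few orders on the way. This relation is preserved by smooth functions, and it implies $\la\nabla f\simeq0$.

\section{Characteristic boundaries of the interaction region}
\subsection{Interaction of two fan waves}
Let $e_{ij}$ be the unit vector in the span of $n_i,n_j$ with $e_{ij}\cdot n_i=0$ and $e_{ij}\cdot n_j>0$. Inside the $i$-th fan, the plane $\zeta_j=1$ continues as a characteristic cylinder $\xi\cdot e_{ij}=h(\zeta_i)$, where $h-ch'=c\sqrt{1+h'^2}$. Solving this equation gives $h=c\,b_{ij}$ with
\begin{equation}\label{cyl}
b_{ij}^2=\frac{1+k}{1-k}+\Big(\frac{1-n_i\cdot n_j}{1+n_i\cdot n_j}-\frac{1+k}{1-k}\Big)c^{\ka-1}\simeq\frac{1+k}{1-k}.
\end{equation}
Here we used that $c\,\frac{d}{d\zeta_i}c^{\ka-1}=\frac{1-k}{1+k}c^{\ka-1}$. The two cylinders in the $i$-th fan intersect in a curve $\mathcal E_i$ issuing from $P$.

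We now fix the pair $(1,2)$. Write $\xi=(\xi',\xi_3)$, where $\xi'$ lies in the span of $n_1,n_2$, and orient the $\xi_3$-axis so that $n_3$ has a positive component along it. Until the end of Section 2.3, $\varrho(\xi')$ denotes the 2D version of $r$, and $\la=k\varrho$. The cylinders between the fans $1$ and $2$ give two curves $\Gamma_1,\Gamma_2$ in the $\xi'$-plane, issuing from $P'$. On $\Gamma_1$ we have
$$\nabla\varrho=\frac{n_1+b_{12}e_{12}}{\sqrt{1+k(1+b_{12}^2)}},$$
and similarly on $\Gamma_2$. We use the coordinates $s=-\varrho$ and $y$, the component of $\xi'$ orthogonal to $n_1+n_2$.

The existence of the double wave is due to Li and Zheng \cite{LZ}. We need the following quantitative form.

\begin{lem}\label{double}
The double wave $\phi_{12}$ exists and is smooth in the region $\mathcal D$ of the $(s,y)$-plane between $\Gamma_1$ and $\Gamma_2$, for all $s<0$. It agrees with $\phi_i$ to first order on $\Gamma_i$, and $\nabla\varrho\simeq\text{const}$ in $\mathcal D$.
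\end{lem}
\begin{proof}
Write $\nabla\varrho=q(\cos\vartheta,\sin\vartheta)$, with $\vartheta$ measured from $n_1+n_2$. Put
$$m^2=\frac{q^2}{1-kq^2}-1,\qquad \Theta=\int_{q_*}^q\frac{m\,dq}{q},\qquad q_*^2=\frac2{1+k},\qquad R_\pm=\Theta\pm\vartheta .$$
Let $\pa_\parallel$ and $\pa_\perp$ be the unit derivatives along and across $\nabla\varrho$. Equation \eqref{req} and the condition $\operatorname{curl}\nabla\varrho=0$ are equivalent to
\begin{equation}\label{diag}
\bar\pa_\pm R_\pm=-F(\Theta),\qquad F=\frac{(1+k)q^2-2}{q^2m},
\end{equation}
where
$$\bar\pa_\pm=-\frac\la q\Big(\pa_\parallel\mp\frac1m\pa_\perp\Big)=\la\big(\pa_s+\Lambda_\pm(R)\pa_y\big).$$
We have $F(0)=0$, $F'(0)=2(1-k)$, and $\Lambda_+(0)=-\Lambda_-(0)\ne0$. The curves $\Gamma_1,\Gamma_2$ are characteristics of different families, and $R_\pm\simeq0$ on them by \eqref{cyl}. This Goursat problem has a local smooth solution, which continues as long as it is bounded in $C^1$; see \cite{LiYu}.

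The right side of \eqref{diag} is a negative multiple of $R_++R_-$. Hence $R_\pm$ is a convex combination of its boundary value and of earlier values of $-R_\mp$. This gives $|R_\pm|\lesssim\delta$.

Let $D_j^\pm=\la^j\pa_y^jR_\pm$, and suppose that $D_i^\pm=O(\delta)$ for $i<j$. Differentiating \eqref{diag} gives
$$\bar\pa_+D_j^+=-(1-k+jk)D_j^+-(1-k)D_j^-+O\big(\delta+(\delta+|D_1|)|D_j|\big).$$
We also have
\begin{equation}\label{trade}
(\Lambda_+-\Lambda_-)D_j^\pm=(\bar\pa_+-\bar\pa_-)D_{j-1}^\pm ,
\end{equation}
and $\bar\pa_-D_{j-1}^-=O(\delta)$ by the equation. So $\tilde D=D_j^++\frac{1-k}{2\Lambda_+(0)}D_{j-1}^-$ satisfies
$$\bar\pa_+\tilde D=-(1-k+jk)\tilde D+O\big(\delta+(\delta+|D_1|)|D_j|\big).$$
The $\bar\pa_+$-curves enter $\mathcal D$ through the boundary that is tangent to $\bar\pa_-$. There \eqref{trade} and the equations express $D_j^+$ through tangential derivatives of the data and lower order terms, so $\tilde D=O(\delta)$ on that boundary. The same argument applies to $D_j^-$. The damping and a continuity argument now give $D_j^\pm=O(\delta)$. Derivatives in $s$ follow from \eqref{diag}. Finally, the condition $\operatorname{curl}\nabla\varrho=0$ allows us to recover $\xi'(s,y)$ by integration.
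\end{proof}

\subsection{The front of the third wave}
In the double wave we seek this front as a graph $\xi_3=X(\xi')$. It is characteristic if
\begin{equation}\label{eik}
X+U'\cdot\nabla X=c\sqrt{1+|\nabla X|^2},
\end{equation}
where $U'=u-\xi'$. Let $X_0$ describe the plane $\zeta_3=1$, and let $X_i$ describe its continuation \eqref{cyl} in the $i$-th fan.

\begin{lem}\label{front}
Equation \eqref{eik} has a solution $X\in C^2(\mathcal D)$ which agrees with $X_i$ to first order on $\Gamma_i$. The ray issuing from $P'$ divides $\mathcal D$ into two halves, and $X/\la\simeq(1-2k)^{-1/2}$ on each of them.
\end{lem}
\begin{proof}
Put $X=\la\mu$. By \eqref{rec}, equation \eqref{eik} reads
$$\mu-\nabla\varrho\cdot(k\mu\nabla\varrho+\la\nabla\mu)=\sqrt{1-kq^2}\,\sqrt{1+|k\mu\nabla\varrho+\la\nabla\mu|^2}.$$
For $R_\pm=0$ it has the solution $\mu_*=(1-2k)^{-1/2}$. The linearization there is $2\la\pa_s\dot\mu+(1-2k)\dot\mu=0$. Hence the equation can be written as
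$$\la\pa_s\mu+\mathcal H(\mu,\la\pa_y\mu,R_\pm)=0,$$
where at $(\mu_*,0,0)$ we have $\mathcal H=0$, $\pa_1\mathcal H=(1-2k)/2>0$ and $\pa_2\mathcal H=0$. The rays are thus nearly parallel to the $s$-axis, and they enter $\mathcal D$ transversally through $\Gamma_1$ and $\Gamma_2$. On $\Gamma_i$ we have $X_i/\la\simeq\mu_*$ by \eqref{cyl}. Transversality shows that $\nabla X=\nabla X_i$ there, and that all boundary derivatives have the required size.

Put $\mu_j=\la^j\pa_y^j(\mu-\mu_*)$. Along a ray,
$$\la\frac{d\mu_j}{ds}=-\Big(\frac{1-2k}2+jk\Big)\mu_j+O(\delta)+\text{terms at least quadratic in }\mu_0,\dots,\mu_{\max(j,1)} .$$
A continuity argument gives $\mu_j=O(\delta)$. The bound for $\mu_2$ prevents the rays from crossing. The two families of rays have the same data at $P'$, so they share the ray from $P'$, and $X\in C^1$.

It remains to match the second derivatives. At $P'$, the differences $D^2\phi_{12}-D^2\phi_1$ and $D^2\phi_{12}-D^2\phi_2$ are multiples of $n_2\otimes n_2$ and $n_1\otimes n_1$, respectively. Hence
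\begin{equation}\label{add}
D^2\phi_{12}(P')=D^2\phi_1+D^2\phi_2 .
\end{equation}
So the first order variations of $(u,c)$ at $P'$ are additive, and $\tilde X=X_1+X_2-X_0$ solves \eqref{eik} up to $O(|\xi'-P'|^2)$. Moreover, $X_2-X_0=O((\zeta_2-1)^2)$, and $\Gamma_1$ is tangent to $\zeta_2=1$ at $P'$. So $\tilde X=X_1+O(|\xi'-P'|^4)$ on $\Gamma_1$, and likewise on $\Gamma_2$. By transversality, both halves of $X$ have the Hessian $D^2\tilde X$ at $P'$. Along the dividing ray, the two one-sided values of $\mu_2$ solve the same Riccati equation. They are therefore equal.
\end{proof}

\subsection{The jump of the velocity gradient}
Put $f=X(\xi')-\xi_3$ and $\nu=\nabla f/|\nabla f|$.

\begin{lem}\label{jump}
There is a continuous function $a$ on $\mathcal D$, with $a\simeq\text{const}$ on each half, such that $\hat\phi=\phi_{12}+af^2/2$ solves \eqref{pot} up to $O(f^2)$ on each half. On $\mathcal E_i$, $i=1,2$, it satisfies
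\begin{equation}\label{edge}
D^2\hat\phi=D^2\phi_{12}+D^2\phi_{i3}-D^2\phi_i .
\end{equation}
\end{lem}
\begin{proof}
Let $G$ be evaluated on $\phi_{12}$. Passing to $\hat\phi$ changes it by $afG'+O(f^2)$, where
$$G'=-2k(U\cdot\nabla f)I-U\otimes\nabla f-\nabla f\otimes U .$$
By \eqref{eik}, $U\cdot\nabla f=c|\nabla f|-f$. Hence $G(\nabla f,\nabla f)=2c|\nabla f|f+O(f^2)$. It follows that \eqref{pot} holds up to $O(f^2)$ if and only if, on $f=0$,
\begin{equation}\label{ric}
(U-c\nu)\cdot\nabla a=ba-(1+k)|\nabla f|^2a^2,\qquad b=1+\frac{G:D^2f+G':D^2\phi_{12}}{2c|\nabla f|}.
\end{equation}
This is an equation along the rays of Lemma \ref{front}. Its coefficients are continuous. In the solution \eqref{explicit} we have $(1+k)|\nabla f|^2a=1$ and $b=1$. So $b\simeq1$ on each half, and the linearization of \eqref{ric} has damping rate $1$.

The function $\phi_{i3}-\phi_i$ vanishes to first order on the cylinder $\xi_3=X_i$. Its Hessian on $\mathcal E_i$ is therefore a multiple of $\nu\otimes\nu$. Thus \eqref{edge} prescribes $a$ on $\Gamma_i$, and $a\simeq\text{const}$ there by Lemma \ref{double}. By \eqref{add}, applied to the pairs $(i,3)$, the two prescriptions agree at $P'$. We now integrate \eqref{ric} and its derivatives as in Lemma \ref{front}.
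\end{proof}

\subsection{The Goursat problem}
The three fronts, one for each pair of indices, are joined along the curves $\mathcal E_i$ and form a surface $\Sigma$. From now on $\la=kr$, $s=-r$, and $y\in\R^2$. We seek the triple wave in the form
$$z=z_0+r/p_*+Z(r,y).$$
The linearization of \eqref{req} at $Z=0$ is
$$\frac{2(1+k)p_*^2}{1-2k}Z_{ss}+\frac{2(1+k)p_*^2}{\la}Z_s-\Delta_yZ=0 .$$
We rescale $y$ by a constant so that the wave speed is $1$, and put
$$\beta=\ka-2,\qquad\text{so that}\qquad\frac\beta r=\frac{1-2k}\la .$$
Then \eqref{req} becomes a system for $V=(v,w)=(Z_s,\nabla Z)$:
\begin{equation}\label{sys}
v_s-2g^i\pa_iv-g^{ij}\pa_iw_j+\frac\beta rv=\frac{g^0}\la,\qquad w_s=\nabla v .
\end{equation}
Here and below $\nabla=\nabla_y$. The coefficients are smooth functions of $V$, with $g^i(0)=0$, $g^{ij}(0)=\delta^{ij}$ and $g^0=O(|V|^2)$. We abbreviate \eqref{sys} as
$$\pa_sV+B^i(V)\pa_iV+\frac\beta r\Pi V=f(V),\qquad \Pi V=(v,0),\qquad f=(g^0/\la,0).$$
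The matrix $S=\operatorname{diag}(1,(g^{ij}))$ is a symmetrizer.

\begin{prop}\label{data}
The following statements hold.
\begin{enumerate}
\item $\Sigma$ is a graph $r=\ell(y)$ over a bounded open set $D$. Extended by zero, $\ell$ is Lipschitz, and $|\nabla\ell|=1+O(\delta)$ a.e. in $D$. The nonempty slices of
$$\Om=\{0<r<\ell(y)\}$$
at fixed $r$ are curvilinear triangles. Their sides have directions within $O(\delta)$ of those of an equilateral triangle.
\item $\Sigma$ consists of six smooth pieces. Near each piece there is a smooth function $\hat V=(\hat Z_s,\nabla\hat Z)$ that solves \eqref{sys} up to $O(\dist(\cdot,\Sigma)^2)$. The traces $J_j=\pa_{s,y}^j\hat V|_\Sigma$ satisfy, on each piece,
$$\la^j|J_j|+\la^{j+1}|\nabla J_j|\lesssim\delta\qquad(j=0,1,2).$$
Moreover, $J_0$ and $J_1$ are continuous on $\Sigma$.
\item The matrix $B_\nu=I+\pa_i\ell\,B^i(J_0)$ satisfies $SB_\nu\ge0$.
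\end{enumerate}
\end{prop}
\begin{proof}
Each front is parametrized over $\mathcal D$ by a map whose derivative is within $O(\delta)$ of a constant. Any two points of $\mathcal D$ are joined by a path of length comparable to their distance. Hence each front projects injectively to the $y$-plane.

The projections of the $\mathcal E_i$ are nearly parallel to three directions at mutual angles $2\pi/3$. Prolonged by half-lines, they divide the plane into three sectors. Every point of a front is reached from one of its two edges along a ray, and the projected rays are nearly parallel to the bisector of the corresponding sector. So each front projects into its own sector, and $\Sigma$ is a graph. On a front we have $r=\varrho\sqrt{1+k\mu^2}$. Hence $r\to0$ at $\pa D$, and each level curve of $r$ is a single arc joining the two edges. This proves (1).

For (2), we use the function $\hat\phi$ of Lemma \ref{jump}. Lemmas \ref{double}--\ref{jump} give $\nabla r\simeq p_*\nabla z$, $D^2\hat\phi\simeq A_*$ and $\la D^3\hat\phi\simeq0$ on each half of each front. Now use \eqref{rec}. The right side of \eqref{edge} is the same for the two fronts that meet along $\mathcal E_i$. Together with the continuity of $a$, this gives the continuity of $J_1$.

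The eigenvalues of $B_\nu$ are within $O(\delta)$ of $0,1,2$. One of them is zero because $\Sigma$ is characteristic. Since $SB_\nu$ is symmetric, (3) follows.
\end{proof}

Our task is to solve \eqref{sys} in $\Om$ with $V=J_0$ on $\Sigma$.

\section{The linear Goursat problem}
\subsection{Function spaces}
Put $\sigma=1/25$, and fix a cutoff $\chi$ which equals $1$ on the unit disc and is supported in the disc of radius $2$. Define the local norms and the weight
$$|h|_{r,y}=\la^{-1}\|h\|_{L^2(B(y,\la))},\qquad \|h\|_{r,y}=\|\chi\,h(y+\la\,\cdot)\|_{H^\sigma(\R^2)},\qquad \Phi=\Big(\frac r{r+\ell(y)}\Big)^\ep .$$
The constant $\ep>0$ is fixed in Lemma \ref{low}. Since $\ell$ is Lipschitz,
\begin{equation}\label{weight}
\Phi(r',y')\lesssim(r'/r)^\ep\Phi(r,y)\qquad\text{if }r\lesssim r'\text{ and }|y'-y|\lesssim r'.
\end{equation}
We use three standard facts in $\R^2$. First, $H^\sigma\subset L^{p_0}$ for some $p_0>2$. Second, $W^{1,p_0}$ functions are bounded and are multipliers of $H^m$ for $|m|\le1$. Third, compactly supported functions in $L^\infty\cap BV$ lie in $H^{1/4}$.

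Let $\mathcal L=\{|r-\ell(y)|\le\la\}$ be the layer around $\Sigma$. On it $\Phi\gtrsim1$. We apply Whitney's extension theorem \cite[Ch.~VI]{St} to $(J_0,J_1)$ on balls of radius a small multiple of $\la$, and use a partition of unity. This gives a $C^{1,1}$ function $V^e$, supported in $\mathcal L$, with these values and first derivatives on $\Sigma$. It satisfies
$$|V^e|+\la|\pa V^e|+\la^2|\pa^2V^e|\lesssim\delta,\qquad \la^2|\pa^3V^e|\lesssim\delta/\dist(\cdot,\Sigma).$$
These bounds imply $\la^2\|\one_\Om\nabla^2V^e\|_{r,y}\lesssim\delta\Phi$.

Let $C\delta\le M\ll1$. We denote by $\mathcal X$ the set of locally Lipschitz functions $V$ on $\{r>0\}$ such that $V(r,\cdot)\in H^2_{\rm loc}$, $V=V^e$ outside $\Om$, and
\begin{equation}\label{class}
|V|+\la|\pa_sV|\le M,\qquad \la|\nabla V|+\la^2\|\one_\Om\nabla^2V\|_{r,y}\le M\Phi .
\end{equation}
This set contains $V^e$. It is convex, and it is compact for locally uniform convergence. For $V\in\mathcal X$, the gradient $\nabla V$ is continuous and equals $\nabla V^e$ on $\Sigma$.

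Fix $\bar V\in\mathcal X$. In the rest of this section and in Section 4, the coefficients $B^i$, $S$, $f$ and the $g$'s are evaluated at $\bar V$. Put
$$\mathcal P_0=\pa_s+B^i\pa_i,\qquad \mathcal P=\mathcal P_0+\frac\beta r\Pi .$$
We have $|\pa B|+|\pa S|\lesssim M/\la$. By the energy method for Lipschitz coefficients \cite{Ka}, the evolution operator of $\mathcal P_0$ from $r'$ to $r<r'$ has norm $\lesssim(r'/r)^{C\ka M}$ on $L^2$ and on $\dot H^1$, hence on the intermediate spaces. The propagation speed is at most $2$. Since $\nabla B\in W^{1,p_0}_{\rm loc}$, the adjoint problem is well posed in $H^1$, and the Cauchy problem is also well posed in $H^{-1}$.

\subsection{Sources on the characteristic boundary}
Let $\delta_\Sigma=\delta(s+\ell(y))$, so that $\mathcal P_0\one_\Om=B_\nu\delta_\Sigma$. A \emph{cell} is a ball with center $(r',y')$ whose radius is a small fixed multiple of $\la'=kr'$. The $L^2$ estimate in the next proof is the usual flux estimate on a weakly spacelike surface; compare \cite{Ho}.

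\begin{lem}\label{cell}
Let $\mathcal P_0Y=R+B_\nu g\,\delta_\Sigma$, where the sources are supported in a cell and $Y=0$ for large $r$. Suppose that
$$\la'^3\sup_r\|R\|_{r,y'}+\la'^2\|g\|_{L^\infty}+\la'\!\int|\nabla g|\le H .$$
Then
$$\|Y(r)\|_{L^2}+\la'^\sigma\|Y(r)\|_{\dot H^\sigma}\lesssim(r'/r)^{C\ka M}H/\la' .$$
\end{lem}
\begin{proof}
Rescale so that $\la'=H=1$. By the bounds on the evolution operator, it suffices to take $R=0$ and to consider times $s_1$ in the time range of a slightly larger cell.

Let $\Psi$ solve $\pa_s(S\Psi)+\pa_i(SB^i\Psi)=0$ backward from data $S\Psi(s_1)\in H^1$. The energy identity in $\Om\cap\{s<s_1\}$ bounds $\int(SB_\nu\Psi,\Psi)\,dy$, taken over the relevant part of $\Sigma$, by $C\|\Psi(s_1)\|_{L^2}^2$. We have
$$\langle Y(s_1),S\Psi(s_1)\rangle=\int_{\Sigma\cap\{s<s_1\}}(SB_\nu g,\Psi)\,dy,$$
and $SB_\nu\ge0$. So the Cauchy--Schwarz inequality gives $\|Y(s_1)\|_{L^2}\lesssim\|g\|_{L^2}$.

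Now let $g_h(y)$ be a mollification of $g$ at a small scale $h$. Write $Y=\one_\Om g_h+Y_1+Y_2$, where
$$\mathcal P_0Y_1=-\one_\Om B^i\pa_ig_h,\qquad \mathcal P_0Y_2=B_\nu(g-g_h)\delta_\Sigma .$$
The slices of $\Om$ have locally bounded perimeter. Hence $\|\one_\Om g_h+Y_1\|_{H^{1/4}}\lesssim h^{-2}$. By the first part of the proof, $\|Y_2\|_{L^2}\lesssim h^{1/2}$. Choosing $h\sim2^{-j/10}$, we see that the part of $Y$ with frequencies of size $2^j$ has $L^2$ norm $\lesssim2^{-j/20}$. Since $\sigma<1/20$, the lemma follows.
\end{proof}

\subsection{Existence and regularity}
\begin{prop}\label{lin}
There is a unique locally Lipschitz function $V$ such that $\mathcal PV=f$ in $\Om$ and $V=V^e$ outside $\Om$. It satisfies \eqref{class} on each set $\{r\ge r_1>0\}$ with some finite constant in place of $M$. In $\Om$ we have $V=(Z_s,\nabla Z)$ for a function $Z$ that equals $\hat Z$ on $\Sigma$. The functions $Y_{jl}=\one_\Om\pa_j\pa_lV$ satisfy
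\begin{equation}\label{Yeq}
\mathcal PY_{jl}=B_\nu\,\pa_j\pa_l\hat V\,\delta_\Sigma+R_{jl},
\end{equation}
where
$$R_{jl}=\one_\Om\big(\pa_j\pa_lf-\pa_j\pa_lB^i\,\pa_iV\big)-\pa_jB^i\,Y_{il}-\pa_lB^i\,Y_{ji}.$$
\end{prop}
\begin{proof}
We work in $r\ge r_1$. The proof has two steps.

\noindent\textbf{1.} The function $F=f-\mathcal PV^e$ is Lipschitz and vanishes on $\Sigma$. So $\mathcal PW=\one_\Om F$ has a solution that is continuous in $s$ with values in $H^1$ and vanishes for large $r$. Since $SB_\nu\ge0$, the energy estimate in $\{r>\ell(y)\}$ shows that $W=0$ there. Put $V=V^e+W$. Uniqueness follows from the $L^2$ estimate.

Let $Q_j=\pa_jV$, and let $Q_j^\Sigma(y)$ be the trace of $\pa_j\hat V$ on $\Sigma$, which is Lipschitz. Differentiating the equation for $W$, we find that $W_j'=\one_\Om(Q_j-Q_j^\Sigma)$ solves
\begin{equation}\label{Wprime}
\mathcal PW_j'=\one_\Om\big(h_j-\mathcal PQ_j^\Sigma\big),\qquad h_j=\pa_jf-\pa_jB^i\,Q_i .
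\end{equation}

\noindent\textbf{2.} Define $Y_{jl}=\pa_lW_j'+\one_\Om\pa_lQ_j^\Sigma$, which lies in $L^\infty H^{-1}$. We differentiate \eqref{Wprime} in the sense of distributions. For this we write $\one_\Om Q_i=W_i'+\one_\Om Q_i^\Sigma$ in $h_j$. We also use the identity
$$\pa_i(\one_\Om\pa_lq)-\pa_l(\one_\Om\pa_iq)=(\pa_i\ell\,\pa_lq-\pa_l\ell\,\pa_iq)\,\delta_\Sigma,$$
which holds for every Lipschitz $q(y)$ by mollification. We obtain \eqref{Yeq}, with the coefficient of $\delta_\Sigma$ equal to
$$B_\nu\pa_lQ_j^\Sigma+\pa_l\ell\,\big(\pa_jf-\pa_jB^i\,Q_i^\Sigma-\mathcal PQ_j^\Sigma\big).$$
On $\Sigma$ we have $\pa_iQ_j^\Sigma=\pa_i\pa_j\hat V-\pa_i\ell\,\pa_s\pa_j\hat V$. Moreover, $\hat V$ satisfies the differentiated system on $\Sigma$, and $(\bar V,\nabla\bar V)=(\hat V,\nabla\hat V)$ there. So the bracket equals $B_\nu\pa_s\pa_j\hat V$, and the coefficient equals $B_\nu\pa_j\pa_l\hat V$, as claimed.

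In the term of $R_{jl}$ that contains $\pa_iV$, we substitute
$$W_i'=(1-\Delta)^{-1}\big(W_i'-\pa_n(Y_{in}-\one_\Om\pa_nQ_i^\Sigma)\big),$$
and regard $W_i'\in L^2$ on the right as known. Then \eqref{Yeq} is a linear system for $Y$ whose zero order part is bounded on both $H^{-1}$ and $H^\sigma$. By Lemma \ref{cell} and iteration, it has a solution in $L^\infty H^\sigma$. By uniqueness in $H^{-1}$, this solution is $Y$.

Thus $W_j'\in L^\infty H^{1+\sigma}$. It follows that $V(r,\cdot)\in H^2$ and $Y=\one_\Om\nabla^2V$. The equation then shows that $V$ is Lipschitz. Finally, we define $Z$ by integrating $v$ in $s$, starting from $\hat Z|_\Sigma$. Since $w_s=\nabla v$ and $V=\hat V$ on $\Sigma$, we have $\nabla Z=w$.
\end{proof}

\section{A priori estimates up to the vacuum}
\subsection{The damped wave equation}
We first study the system
\begin{equation}\label{EPD}
\psi_s=\pi+F_0,\qquad \pi_s+\frac\beta r\pi-\Delta\psi=\dv F_1 .
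\end{equation}
The tools are a modified energy in Fourier space, as in \cite{SK}, and an exponentially weighted energy. Put $\omega=\exp(-\frac12\ka^{0.01})$. Any fixed power of $\ka$ times $\omega$ is bounded.

\begin{lem}\label{low}
There is $\ep\in(0,\frac18]$, depending only on $\gamma_1$ and satisfying $4\ep\ka\le\beta$, with the following property. Let $(\psi,\pi)$ solve the homogeneous system \eqref{EPD} with data $(F_0,\dv F_1)$ at $r'>r$. Put
$$d^2=\la'(r'-r)+\la'^2,\qquad m=\la'/d,\qquad \mathcal B=B(y,\ka^{0.01}d).$$
Then
\begin{equation}\label{kernel}
\la'|\psi|_{r,y}\lesssim m\|F_0\|_{L^2(\mathcal B)}+m^2\|F_1\|_{L^2(\mathcal B)}+\omega\Big(\frac{r'}r\Big)^{1-2\ep}\|(F_0,F_1)\|_{L^2(B(y,2r'))}.
\end{equation}
\end{lem}
\begin{proof}
By finite propagation speed we may assume that $F=(F_0,F_1)$ is supported in $B(y,2r')$. The proof has three steps.

\noindent\textbf{1.} Let $\eta$ be the frequency, and put $\vartheta=\la|\eta|^2/(1+\la^2|\eta|^2)$. Then $\vartheta\le\min(|\eta|,1/\la)$ and $|\vartheta_s|\le\vartheta/r$. For a small fixed $\alpha>0$, the quantity
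$$L=|\hat\pi|^2+|\eta|^2|\hat\psi|^2+2\alpha\vartheta\operatorname{Re}\big(\hat\pi\,\overline{\hat\psi}\big)$$
satisfies $L_s\le-\alpha'\vartheta L$ with $\alpha'>0$. Indeed, the cross term in $L_s$ is $O(\alpha\vartheta|\hat\pi||\hat\psi|/\la)$. It is absorbed by $\alpha\vartheta|\eta|^2|\hat\psi|^2$ and $(1-2k)|\hat\pi|^2/\la$.

Let $G_0$ and $G_1$ be the values of $\hat\psi(r)$ for the data $(1,0)$ and $(0,1)$ at $r'$. Integration gives, for small $\ep$,
$$|G_0|+|\eta||G_1|\lesssim e(r,r'):=\Big(\frac{1+\la^2|\eta|^2}{1+\la'^2|\eta|^2}\Big)^{\ep\ka}.$$
Note that $e(r,r')\ge(r/r')^{\beta/2}$. Put $\psi_0(r)=-(r/r')^\beta r/(\beta+1)$. Duhamel's formula gives
$$G_1=\psi_0+\frac{r'}{\beta+1}G_0-|\eta|^2\int_r^{r'}G_1(r,r'')\psi_0(r'')\,dr''.$$
Since $e(r,r'')e(r'',r')=e(r,r')$, this yields $|G_1|\lesssim\la'(1+\la'|\eta|)e$. Hence
\begin{equation}\label{mult}
|G_0|\lesssim e,\qquad |\eta||G_1|\lesssim\min(1,\la'|\eta|)\,e .
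\end{equation}

\noindent\textbf{2.} For any multiplier $G$ we have
$$|G(D)F|_{r,y}\lesssim\Big(\|G\|_{L^2(|\eta|\le1/\la)}+\la^{-1}\sup_{|\eta|\ge1/\la}|G|\Big)\|F\|_{L^2}.$$
The function $e$ decreases in $|\eta|$. Since $\ka>2$, it satisfies $e\lesssim(1+\la'|\eta|)^{-4\ep}$ for $|\eta|\le1/\la$. Thus
\begin{equation}\label{crude}
\la'|\psi|_{r,y}\lesssim(r'/r)^{1-4\ep}\|F\|_{L^2}.
\end{equation}
This proves \eqref{kernel} if $\ep\ka<2$, because then $\omega\gtrsim1$. So assume that $\ep\ka\ge2$.

We claim that the part of $F$ supported in $\mathcal B$ contributes the first two terms of \eqref{kernel}. If $r'-r\le\la'$, this follows from \eqref{crude}. Otherwise, for $|\eta|\le1/\la$,
$$e\le\big(1+kd^2|\eta|^2/4\big)^{-\ep\ka}\lesssim(1+d^2|\eta|^2)^{-2},$$
and the claim follows from \eqref{mult}.

\noindent\textbf{3.} Let $F$ vanish in $\mathcal B$. We can write $\pi=\dv\Xi$, where $\Xi_s+(\beta/r)\Xi=\nabla\psi$ and $\Xi(r')=F_1$. With the weight $\varpi(y')=e^{-2|y'-y|/d}$,
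$$\frac d{ds}\int\varpi(\psi^2+|\Xi|^2)\le\int\varpi\Big(\frac4d|\psi||\Xi|-\frac{2\beta}r|\Xi|^2\Big)\le\frac{2r}{\beta d^2}\int\varpi\psi^2 .$$
The last coefficient has integral $O(1)$ between $r$ and $r'$. Hence $\la'|\psi|_{r,y}\lesssim(r'/r)\omega^2\|F\|_{L^2}$. The geometric mean of this bound and \eqref{crude} is the last term of \eqref{kernel}.
\end{proof}

\begin{lem}\label{dyadic}
Consider the contribution to $|\psi|_{r,y}$ of the sources in \eqref{EPD} with $2^jr\le r'\le2^{j+1}r$ and $|y'-y|\le2r'$.
\begin{enumerate}
\item If $F_0=0$ and $\la'|F_1|_{r',y'}\le H$, it is $\lesssim(\ka^{0.51}+\omega\ka^22^{j(1-2\ep)})H$.
\item If $F$ is supported in $\mathcal L$ and $\la'|F|\le H$, it is $\lesssim(\ka^{0.27}+\omega\ka^22^{j(1-2\ep)})H$.
\end{enumerate}
\end{lem}
\begin{proof}
We integrate \eqref{kernel} in $r'$. The last term gives the terms with $\omega$.

In case (1) we have $\|F_1\|_{L^2(\mathcal B)}\lesssim\ka^{0.01}H/m$. Also $m=(1+(r'-r)/\la')^{-1/2}$, so $\int m\,dr'/\la'\lesssim\ka^{1/2}$.

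In case (2) we divide the interval into parts on which $d\sim2^i\la'$, with $1\le2^i\lesssim\ka^{1/2}$. On such a part put $\Lambda=\ka^{0.01}d$. Over a disc of radius $\Lambda$, the layer has volume $\lesssim\Lambda^2\la'$ and occupies an $r'$-interval of length $\lesssim\Lambda$. By the Cauchy--Schwarz inequality, this part contributes at most $C2^{-i}(\Lambda/\la')^{3/2}H\sim\ka^{0.015}2^{i/2}H$. We sum over $i$.
\end{proof}

\subsection{Uniform estimate}
\begin{prop}\label{apriori}
Let $V$ be the solution in Proposition \ref{lin}. Let $N$ be $\delta$ plus the least constant for which $V$ satisfies \eqref{class} on $\{r\ge r_1\}$. Then
\begin{equation}\label{final}
N\le C_1\big(\ka^{0.28}\delta+\ka^{0.52}M(M+N)\big),
\end{equation}
where $C_1$ does not depend on $r_1$, $M$, $\bar V$ or $\gamma\in(1,\gamma_1]$.
\end{prop}
\begin{proof}
Let $E$ denote the bracket in \eqref{final}. With suprema over $r\ge r_1$, put
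$$N_w=\sup\frac{\la|\nabla w|_{r,y}}\Phi,\qquad N_Y=\sup\frac{\la^2\|Y\|_{r,y}}\Phi,\qquad N_Q=\sup\frac{\la|\nabla V|}\Phi .$$
The proof has five steps.

\noindent\textbf{1. Estimate of $N_w$.} On the whole space we have $\mathcal PV=f+T$, where $T=(T^v,T^w)$ vanishes in $\Om$ and equals $\mathcal PV^e-f$ outside. Both $T$ and $\operatorname{curl}w$ are supported in $\mathcal L$ and are Lipschitz, because they vanish on $\Sigma$. They are $O(\delta/\la)$, and their gradients are $O(\delta/\la^2)$. Put
$$\mathcal N=2g^i\pa_iv+(g^{il}-\delta^{il})\pa_iw_l+g^0/\la .$$
Let $\pa^\iota$ be a $y$-derivative of order $|\iota|\le1$. Then $\psi=\pa^\iota w_j$ and $\pi=\pa^\iota\pa_jv$ solve \eqref{EPD} with
\begin{equation}\label{src}
F_0=\pa^\iota T^w_j,\qquad (F_1)_l=\pa^\iota\big(\delta_{jl}(\mathcal N+T^v)+\pa_jw_l-\pa_lw_j\big).
\end{equation}
By \eqref{class},
$$\la|\mathcal N|+\la^2|\nabla\mathcal N|_{r,y}\lesssim M(M+N)\Phi .$$
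Take $|\iota|=1$. By \eqref{weight}, Lemma \ref{dyadic} applies with
$$H\lesssim2^{-j(1-\ep)}M(M+N)\Phi/\la\ \text{ in case (1)},\qquad H\lesssim2^{-j(1-\ep)}\delta\Phi/\la\ \text{ in case (2)}.$$
The sum over $j$ converges, and we obtain $N_w\lesssim E$.

\noindent\textbf{2. Estimate of $N_Y$.} Fix $j,l$, and put $\psi=\pa_j\pa_lZ$, a component of $\nabla w$. Then $Y_{jl}=\one_\Om(\psi_s,\nabla\psi)$. The friction in \eqref{Yeq} acts only on the first component. To distribute it evenly, we set
$$Y'=Y_{jl}+\frac\beta{2r}(\one_\Om\psi,0).$$
We have
$$\mathcal P_0(\one_\Om\psi,0)=B_\nu(\psi,0)\delta_\Sigma+\one_\Om(\psi_s-2g^i\pa_i\psi,-\nabla\psi).$$
Therefore
\begin{equation}\label{Yprime}
\Big(\mathcal P_0+\frac\beta{2r}\Big)Y'=B_\nu g'\delta_\Sigma+R_{jl}-\frac\beta r(\one_\Om g^i\pa_i\psi,0)+\frac{1-2k}{4\la^2}(\one_\Om\psi,0),
\end{equation}
where $g'=\pa_j\pa_l\hat V+\frac\beta{2r}(\pa_j\pa_l\hat Z,0)$.

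We estimate the sources. By Proposition \ref{data}, the function $g'$, cut off to a cell, satisfies the hypothesis of Lemma \ref{cell} with $H\lesssim\delta\Phi$. After rescaling to a unit disc, $\la\nabla\bar V$ and $\la\nabla V$ have $W^{1,p_0}$ norms $O(M\Phi)$ and $O(N\Phi)$. So the second and third terms on the right of \eqref{Yprime} satisfy
$$\la^3\|\cdot\|_{r,y}\lesssim M(M+N)\Phi .$$
Interpolation between $L^2$ and $H^{1/4}$ gives
$$\la\|\one_\Om\psi\|_{r,y}\lesssim N_w^{1-4\sigma}N^{4\sigma}\Phi .$$

We decompose the sources into cells and apply Lemma \ref{cell} to $r^{-\beta/2}Y'$. For a cell at $r'$, put $\tau=\ka\log(r'/r)$. By \eqref{weight}, its contribution to $\la^2\|Y'\|_{r,y}/\Phi(r,y)$ is at most a constant times
$$(r/r')^{\beta/2+1-\ep-C\ka M}\big(E+N_w^{1-4\sigma}N^{4\sigma}\big).$$
For small $M$ the first factor is $\lesssim e^{-(1-2k)\tau/4}$. Since $r'-r\le\tau\la'$, only $O((1+\tau)^2)$ cells per unit interval of $\tau$ can influence the disc under consideration. Summing and using Step 1, we get
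$$N_Y\lesssim E+E^{1-4\sigma}N^{4\sigma}.$$

\noindent\textbf{3. Estimates of $N_Q$, $v$ and $\pa_sV$.} In $\Om$ we have
$$\Big(\pa_s+\frac\beta r\Big)\nabla v=O(|Y|)+O(E\Phi/\la^2).$$
We integrate from $\Sigma$ at fixed $y$ and take the norm in $L^2(B(y,\la))$. For $r'\ge r$,
$$\|Y(r')\|_{L^2(B(y,\la))}\lesssim N_Y\Phi(r',y)/\la' ,\qquad\text{and}\qquad \int_r^\infty(r/r')^{\beta-\ep}\frac{dr'}{\la'}\lesssim1 .$$
Hence $\la|\nabla v|_{r,y}\lesssim(E+N_Y)\Phi$. Together with Step 1 and Sobolev's inequality, this gives $N_Q\lesssim E+N_Y$.

Integrating the first equation of $\mathcal PV=f$ in the same way, we get $|v|\lesssim E+N_Q$. The equations then give $\la|\pa_sV|\lesssim E+N_Q$.

\noindent\textbf{4. Estimate of $w$.} Let $(r,y)\in\Om$. Suppose first that $r\ge\ka^{-1/\ep}\ell(y)$. We use \eqref{src} with $\iota=0$, starting at $r_*=10\ell(y)$. There are $O(\log\ka)$ dyadic intervals, and $2^j\lesssim\ka^{1/\ep}$ for each of them. By Lemma \ref{dyadic}, the sources contribute $O(E)$ to $|w|_{r,y}$.

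The data at $r_*$ are of the form treated in Lemma \ref{low}, with $|F|\le|V(r_*,\cdot)|$. The function $V(r_*,\cdot)$ vanishes on $B(y,r_*/5)$. It is therefore $O(\ka N_Q)$ on $B(y,2r_*)$. The first two terms in \eqref{kernel} vanish unless $\ka\lesssim1$, and the last one contains the factor $\omega$. So the data contribute $O(N_Q)$. Thus
$$|w(r,y)|\lesssim|w|_{r,y}+N_Q\lesssim E+N_Q .$$

For smaller $r$ we use $w_s=\nabla v$. The change in $w$ is at most
$$\int_0^{\ka^{-1/\ep}\ell(y)}N_Q\Big(\frac{r'}{\ell(y)}\Big)^\ep\frac{\ka\,dr'}{r'}\lesssim N_Q .$$

\noindent\textbf{5.} Outside $\Om$ the required bounds hold with the constant $C\delta$. Collecting the estimates, we get $N\lesssim E+E^{1-4\sigma}N^{4\sigma}$. Since $N$ is finite, \eqref{final} follows.
\end{proof}

\section{Global solution to the interaction of three fan waves}
\subsection{The triple wave}
We may assume that $C_1$ is large. Choose $M=4C_1\ka^{0.28}\delta$. By \eqref{small}, $\ka^{0.52}M\lesssim\delta_0$. For small $\delta_0$, estimate \eqref{final} therefore gives $N\le M$ for every $r_1$. So the map $\bar V\mapsto V$ takes $\mathcal X$ into itself. It is continuous, by the compactness of $\mathcal X$ and the uniqueness in Proposition \ref{lin}. By the Schauder--Tychonoff theorem it has a fixed point, which solves \eqref{sys} in $\Om$.

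The map $(r,y)\mapsto(y,z_0+r/p_*+Z)$ is bi-Lipschitz from $\Om$ onto a bounded region $\mathcal T$. In $\mathcal T$ the function $r(\xi)$ is $C^2$ and solves \eqref{req}. By \eqref{rec} and \eqref{class}, $c$ has a bounded gradient, and
$$\nabla u=A_*+O(M),\qquad \frac{|U|^2}{c^2}=\frac3{2-\gamma}+O(M).$$
On $\Sigma$, $(u,c)$ agrees with the double waves. At $r=0$ we have $c=0$ and $u=\xi$. The bound $|w_s|\le M\Phi/\la$ is integrable in $r$, locally uniformly in $D$. Hence the vacuum boundary $z=z_0+Z(0,y)$ is Lipschitz, and it is $C^1$ over $D$.

By Proposition \ref{data}(1), any two points of $\mathcal T$ are joined by a path of length comparable to their distance. So $u$ and $c$ are Lipschitz on $\overline{\mathcal T}$, and
\begin{equation}\label{mono}
\big(u(\xi)-u(\tilde\xi)\big)\cdot(\xi-\tilde\xi)\gtrsim|\xi-\tilde\xi|^2\qquad\text{on }\overline{\mathcal T}.
\end{equation}

\subsection{The solution in the whole space}
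We must check that the pieces fit together without overlapping. Let $\mathcal C$ be the closed cone generated by $-n_1,-n_2,-n_3$. Its normal cone at a point $u$ is
$$\mathcal C^\perp(u)=\{\nu\in\overline K:\ \nu\cdot u=0\}.$$

The velocity maps $P$ to $0$, and it maps $\mathcal E_i$ into the edge of $\mathcal C$ generated by $-n_i$. In a double wave, the direction of $\pa_su$ is within $O(\delta)$ of that of $-(n_i+n_j)$. So each open front is mapped into the corresponding open face of $\mathcal C$. In $\mathcal T$, the direction of $\pa_su$ is within $O(M)$ of that of $-(n_1+n_2+n_3)$. So $\mathcal T$ is mapped into the interior of $\mathcal C$. By \eqref{mono} and invariance of domain for manifolds with boundary, $u$ is a homeomorphism of $\mathcal T\cup\Sigma$ onto a relatively open subset $\mathcal U$ of $\mathcal C$.

Consider the points
$$\xi+\nu,\qquad \xi\in\overline{\mathcal T},\quad \nu\in\mathcal C^\perp(u(\xi)).$$
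They form a closed set $\mathcal G_1$. The normal cone is a monotone map. So \eqref{mono} shows that $\xi$ is uniquely determined by $\xi+\nu$ and is a Lipschitz function of it.

Let $\mathcal G\subset\mathcal G_1$ be the subset where $r(\xi)>0$, and let $\operatorname{pr}$ be the orthogonal projection onto $\mathcal C$. The map $u(\xi)+\nu\mapsto\xi+\nu$ is a continuous injection of the open set $\operatorname{pr}^{-1}(\mathcal U)$ onto $\mathcal G$. Hence $\mathcal G$ is open. We define
$$(u,c)(\xi+\nu)=(u,c)(\xi)\quad\text{on }\mathcal G_1,\qquad (u,c)=(\operatorname{pr},0)\quad\text{on }\R^3\setminus\mathcal G .$$
The two definitions agree on $\mathcal G_1\setminus\mathcal G$, because $u(\xi)=\xi$ when $r(\xi)=0$. So $(u,c)$ is Lipschitz on $\R^3$.

If $\xi$ lies in $\mathcal T$, on an open front, on $\mathcal E_i$, or at $P$, then this definition gives the triple wave, a double wave, a fan, or the state at rest in $P+K$, respectively. In the vacuum, $\nabla\operatorname{pr}$ is symmetric and nonnegative, and $(\operatorname{pr}\xi-\xi)\cdot\nabla\operatorname{pr}=0$. Thus $\nabla u$ is symmetric and nonnegative a.e. As functions of $(x,t)$, $u$ and $c$ satisfy
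\begin{equation}\label{sym}
u_t+u\cdot\nabla u+\ka c\nabla c=0,\qquad c_t+u\cdot\nabla c+kc\dv u=0\qquad\text{a.e. in }t>0 .
\end{equation}
Hence $\rho=c^\ka$ and $u$ solve \eqref{Euler} with conservation of energy, and $u$ is bounded where $\rho>0$. The set $\mathcal G$ contains $P+K$ and lies within a bounded distance of $K$. So the data \eqref{initial} are attained. This proves parts (1) and (2) of Theorem \ref{main}.

\subsection{Uniqueness}
We use the relative energy method, as was done for planar rarefaction waves in \cite{CC,FK}. Denote the solution above by $(\bar\rho,\bar u)$, and let $(\rho,u)$ be a bounded admissible weak solution. Put $\bar p=p(\bar\rho)$ and
$$e=\frac{p-\bar p-p'(\bar\rho)(\rho-\bar\rho)}{\gamma-1},\qquad \eta=\frac12\rho|u-\bar u|^2+e .$$
We test the momentum equation with $\bar u$ and the mass equation with $(|\bar u|^2-\ka\bar c^2)/2$. Using \eqref{sym} and the energy inequality, we find for $t>0$
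$$\eta_t+\dv\big(\eta u+(p-\bar p)(u-\bar u)\big)\le-\rho\nabla\bar u(u-\bar u,u-\bar u)-(\gamma-1)e\dv\bar u\le0 .$$

The flux is bounded by $C\eta$. Indeed, if $\rho\ge\bar\rho/2$, then $(p-\bar p)^2\le C\rho e$. If $\rho<\bar\rho/2$, then $|p-\bar p|\le Ce$ and $\bar u$ is bounded. Hence $\int_{|x|<L-Ct}\eta\,dx$ is nonincreasing in $t$ for every $L$.

Since $u$ is bounded, $\rho$ vanishes at distances greater than $Ct$ from $K$. Within that distance $\bar u$ is bounded. Expanding $\eta$, and using the weak continuity of $(\rho,\rho u)$ and the energy inequality at $t=0$, we see that the integral tends to zero as $t\to0$. So $\eta=0$. This completes the proof of Theorem \ref{main}.

\section{Conclusion and further remarks}
We have constructed the global interaction of three fan waves, up to the vacuum, for an open set of trihedral corners for every $\gamma\in(1,2)$. The following computation shows that the limited smoothness of the boundary data is real.

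\begin{rem}\label{rough}
For the octant, the front $X$ is not $C^3$ at $P'$. Put $x_i=\xi_i-1$. Let $\varphi$ be the cubic part of $\phi_{12}-\phi_1-\phi_2$, and suppose that $X-X_1-X_2+X_0$ has a cubic Taylor polynomial $\tilde X$. Both $\varphi$ and $\tilde X$ vanish on the two axes. By Bernoulli's law, the quadratic part of the interaction term in $c$ is
$$k(\pa_1+\pa_2)\varphi-\frac{k^2x_1x_2}{(1+k)^2}.$$
So \eqref{eik} gives
$$(\pa_1+\pa_2)(\tilde X+k\varphi)=\frac{k^2x_1x_2}{(1+k)^2}.$$
But $(\pa_1+\pa_2)\big(x_1x_2(ax_1+bx_2)\big)=ax_1^2+bx_2^2+2(a+b)x_1x_2$, which is never a nonzero multiple of $x_1x_2$. Now $u_3=0$ and $\nabla u_3\ne0$ on the front. Hence the triple wave is not $C^3$ up to its boundary, although the double waves are smooth up to theirs.
\end{rem}

Theorem \ref{main} does not cover corners far from the explicit one. In two dimensions, maximum principles along characteristics give a shock-free solution for every convex wedge. We do not know whether this remains true for every trihedral corner. The case $\gamma\ge2$, in which the friction coefficient $\ka-2$ is not positive, and the 3D interaction of composite waves in nonconvex gases also remain open.

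\end{document}
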